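\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Erd\H{o}s's minimal area problem asks how small the set $\{|p|<1\}$ can be when $p$ is monic of degree $n$ with all zeros in the closed unit disc. The order of magnitude $1/\log n$ is known from work of Krishnapur, Lundberg and Ramachandran and of Pendyala. We prove that the minimal area equals
\[
\frac{\pi}{2\log n}+\frac{\pi\log\log n}{(\log n)^2}+O\Big(\frac1{(\log n)^2}\Big),
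\]
and that the same formula holds when the zeros are confined to the unit circle. We also find the asymptotics at every other fixed level. The minimal area of $\{|p|<t\}$ is asymptotic to $\pi/(2\log\log n)$ for $t>1$, and to $\frac{\pi}{n}\log\frac1{1-t^2}$ for $0<t<1$. The main tool is a sharp form of the area theorem of Nazarov, Polterovich and Sodin for harmonic functions.
\end{abstract}

\title{Sharp asymptotics for the minimal area of polynomial lemniscates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p$ be a monic polynomial of degree $n$ whose zeros lie in the closed unit disc. The question of how small the area of the lemniscate $\{|p|<1\}$ can be goes back to Erd\H{o}s \cite{Erdos}. Erd\H{o}s, Herzog and Piranian \cite{EHP} observed that the minimal area tends to zero. Pommerenke \cite{Pomm} bounded it below by $c/n^4$, and Wagner \cite{Wagner} bounded it above by $C_\delta(\log\log n)^{-1/2+\delta}$. In 2025, Krishnapur, Lundberg and Ramachandran \cite{KLR} placed it between $c/\log n$ and $C/\log\log n$. In 2026, Pendyala \cite{Pend} lowered the upper bound to $C/\log n$, which settled the order of magnitude. These arguments do not show that the minimal area times $\log n$ has a limit. We prove that the limit is $\pi/2$, and we find the next term as well.

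\begin{theorem*}
Let $\PP_n(\overline\D)$ be the set of monic polynomials of degree $n$ with zeros in the closed unit disc, and let $m$ be planar Lebesgue measure. As $n\to\infty$,
\[
\inf_{p\in\PP_n(\overline\D)}m(\{|p|<1\})=\frac{\pi}{2\log n}+\frac{\pi\log\log n}{(\log n)^2}+O\Big(\frac1{(\log n)^2}\Big).
\]
\end{theorem*}

The sets $\{|p|<t\}$ at other levels were also studied in \cite{KLR}. For $t>1$ the minimal area was shown there to have order $1/\log\log n$. Theorem~\ref{thm:above} gives the constant, uniformly in $t$. For $t<1$ the bounds in \cite{KLR} are $c/n^4$ and $C/n$, with the better lower bound $c/(n^2\log n)$ for zeros on the circle, and the order $1/n$ was conjectured. Theorem~\ref{thm:below} proves this conjecture and shows that $z^n-1$ is asymptotically extremal.

The lower bound of \cite{KLR} rests on a theorem of Nazarov, Polterovich and Sodin \cite{NPS}: a harmonic function in the disc that vanishes at the centre and has doubling exponent $\beta$ is negative on a set of area at least $c/\log\beta$. Most of our work goes into replacing this bound by $\pi/(2\log\beta+C)$, which is optimal apart from the value of $C$ (Theorem~\ref{thm:harm}). Wang \cite{Wang} recently found the sharp order for this problem in higher dimensions. For recent work on neighbouring lemniscate problems, see \cite{GR} and \cite{GQ}.

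\vspace{2mm}
\noindent{\bfseries Notation:} We write $\D_r=\{|z|<r\}$, $\D=\D_1$ and $\T=\partial\D$. The letters $c,C$ denote positive constants that may change from line to line. These constants, and those implied by $O(\cdot)$, are absolute. We write $a_n\sim b_n$ if $a_n/b_n\to1$.

\section{Results}

For compact $K\subset\C$, let $\PP_n(K)$ be the set of monic polynomials of degree $n$ with zeros in $K$. Following \cite{KLR}, put
\[
\Lambda_p(t)=\{z\in\C:|p(z)|\le t\},\qquad \Lambda_p=\Lambda_p(1),\qquad \kappa_n(K,t)=\inf_{p\in\PP_n(K)}m(\Lambda_p(t)).
\]
Level curves have zero area, so it does not matter whether the inequality is strict. Clearly $\kappa_n(\overline\D,t)\le\kappa_n(\T,t)$, and both increase with $t$.

\begin{theorem}\label{thm:one}
For all large $n$,
\[
\frac{\pi}{2\log n-4\log\log n+C}\le\kappa_n(\overline\D,1)\le\kappa_n(\T,1)\le\frac{\pi}{2\log n-4\log\log n-C}.
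\]
\end{theorem}

Expanding the fractions gives the theorem stated in the introduction.

\begin{theorem}\label{thm:above}
Let $n\ge3$ and $t>1$, and put
\[
N=\min\Big\{\frac{n}{(\log n)^2},\ \log\frac{n}{\log t}\Big\}.
\]
If $N$ exceeds an absolute constant, then
\[
\frac{\pi}{2\log N+C}\le\kappa_n(\overline\D,t)\le\kappa_n(\T,t)\le\frac{\pi}{2\log N-C}.
\]
In particular, for fixed $t>1$ and large $n$, both minimal areas are $\pi/(2\log\log n+O(1))$.
\end{theorem}

\begin{theorem}\label{thm:below}
Let $t_n\in(0,1)$ with $\inf_n t_n>0$, let $K$ be $\overline\D$ or $\T$, and put
\[
X_n=\frac\pi n\log\frac1{1-t_n^2},\qquad Y_n=\frac{\pi}{2\log n}.
\]
\begin{enumerate}
\item[(a)] If $X_n/Y_n\to0$, then $\kappa_n(K,t_n)\sim X_n$. This applies in particular to every fixed level in $(0,1)$.
\item[(b)] If $X_n/Y_n\to\infty$, then $\kappa_n(K,t_n)\sim Y_n$.
\end{enumerate}
\end{theorem}

\begin{remark}
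It was suggested in \cite{KLR} that $\kappa_n(\overline\D,t)=\kappa_n(\T,t)$. Our results show that the ratio tends to $1$ for every fixed $t>0$. We do not prove exact equality. Nor do we identify the minimizers, the bounded terms in Theorems~\ref{thm:one} and~\ref{thm:above}, or the asymptotics when $X_n$ and $Y_n$ are comparable.
\end{remark}

The lower bounds depend on the following result.

\begin{theorem}\label{thm:harm}
Let $\beta\ge3$. Let $u\not\equiv0$ be harmonic in $\D$, with $u(0)=0$ and
$\sup_{\D}u\le e^{\beta}\sup_{\D_{1/2}}|u|$. Then
\[
m(\{u<0\})\ge\frac{\pi}{2\log\beta+C}.
\]
Conversely, for every large $\beta$ there is such a $u$, even with $\sup_\D|u|\le e^\beta\sup_{\D_{1/2}}|u|$, for which $m(\{u<0\})\le\pi/(2\log\beta-C)$.
\end{theorem}

\section{Overview of main ideas in the proofs}

\subsection{Overview of lower bounds}
Apart from textbook facts, we use only the following result.

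\begin{theorem}[{\cite[Theorem 2.2]{NPS}}]\label{thm:NPS}
Let $u\not\equiv0$ be harmonic in a neighbourhood of $\overline\D$, with $u(0)=0$. Put $\beta=\log(\sup_\D|u|/\sup_{\D_{1/2}}|u|)$. Then $m(\{u<0\}\cap\D)\ge c/\log\max(\beta,3)$.
\end{theorem}

The model for Theorem~\ref{thm:harm} is $F(z)=\exp(e^{Rz})$, for which $\log\beta\approx R$. This function is large in a corridor of length $1$ and width $\pi/R$, and its real part is negative on half of the corridor. We show that a general holomorphic $F$ can do no better in either respect.

First, $\Re F$ takes each sign on about half of the region where $|F'/F|$ is large (Lemma~\ref{lem:half}). The idea of relating the area to $|\nabla\arg F|$ comes from \cite{NPS}. Here we obtain the exact proportion by an integration by parts, whose error is controlled by an Ahlfors--Shimizu type estimate.

Second, if that region is thin, then $\log|F|$ must grow quickly. For this we adapt Carleman's differential inequality \cite{Carleman}, replacing arc length by a weighted length that ignores the places where $|F'/F|$ is small. Theorem~\ref{thm:NPS} serves to start the growth.

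For polynomials, $\beta\le Cn$, and this gives the leading term in Theorem~\ref{thm:one}. The second term has a different source. A large $\beta$ forces $|p|$ to be very close to $1$ near the origin. An identity for the inverse branches of $p$ (Lemma~\ref{lem:branches}) then produces area of order $\beta/n$ near $\T$. The sum $\pi/(2\log\beta)+c\beta/n$ is smallest when $\beta$ has order $n/(\log n)^2$. The same identity handles the levels below $1$.

\subsection{Overview of upper bounds}
As in \cite{NPS} and \cite{KLR}, we truncate the Taylor series of an entire function that behaves like $\exp(e^{\zeta})$ in a half-strip. As in \cite{Pend}, we multiply the result by an exponentially small factor, which is what allows $R\approx\log n$. There are two changes. We count only the half of the corridor on which the sign is unfavourable. And instead of discretizing a measure, we place the zeros on $\T$ by the classical device of adding a polynomial to its reciprocal.

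\section{Proofs of upper bounds in Theorems~\ref{thm:one}, \ref{thm:above}, \ref{thm:below}}

\begin{lemma}\label{lem:q}
There is a constant $C_1\ge1$ such that for every $R\ge1$ there is a polynomial $q$ with $q(0)=0$ and
\[
\deg q\le C_1Re^R,\qquad \max_{\overline\D}|q|\le\exp(C_1e^R),\qquad m(\{\Re q<1\}\cap\D)\le\frac{\pi}{2R}+\frac{C_1}{R^2}.
\]
\end{lemma}

\begin{proof}
Write $\zeta=x+iy$ and $\Pi=\{x>0,\ |y|<\pi/2\}$. There are an entire function $E$ and a constant $C_0$ with
\[
|E(\zeta)-\mathbf 1_\Pi(\zeta)\exp(e^\zeta)|\le C_0\qquad(\zeta\in\C).
\]
This is classical; see \cite[Section 6]{NPS}. To construct $E$, take a smooth cutoff $\chi=\chi_1(x)\chi_2(y)$ that equals $1$ on $\{x\ge0,\ |y|\le3\pi/4\}$ and vanishes off $\{x\ge-1,\ |y|\le\pi\}$. The function $\exp(e^\zeta)\bar\partial\chi$ is bounded and integrable, so its Cauchy transform is bounded. Subtract that transform from $\chi\exp(e^\zeta)$.

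Fix $x_0>0$ with $\Re E(x_0)\ge C_0+2$, and put $q_0(z)=E(x_0)-E(x_0+Rz)$. If $z\in\D$ and $\Re q_0(z)<2$, then $\zeta=x_0+Rz$ satisfies
\[
0<x<R+x_0,\qquad |y|<\pi/2,\qquad \cos(e^x\sin y)>0.
\]
For fixed $y$ with $b=|\sin y|>0$, the set of such $x$ has length
\[
\frac{R+x_0}2+\frac12\int_b^{be^{R+x_0}}\frac{\sgn(\cos v)}{v}\,dv\le\frac R2+\frac12\log\frac1b+C.
\]
Integrating in $y$ and rescaling gives $m(\{\Re q_0<2\}\cap\D)\le\pi/(2R)+C/R^2$.

For $|z|\le1+1/R$ we have $|q_0|\le\exp(Ce^R)$. Hence on $\overline\D$ the Taylor polynomial of degree $d$ differs from $q_0$ by at most $R\exp(Ce^R)(1+1/R)^{-d}$. This is at most $1$ for some $d=O(Re^R)$. Let $q$ be that Taylor polynomial.
\end{proof}

The converse part of Theorem~\ref{thm:harm} follows by taking $u=\Re q$ with $C_1e^R=\beta$. Indeed, for large $R$ the area bound forces $\sup_{\D_{1/2}}|u|\ge1$.

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:one} and~\ref{thm:above}]
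Let $t\ge1$, and set $N=n/(\log n)^2$ if $t=1$. In all cases $\log t\le ne^{-N}$ and $N\le n/(\log n)^2$. Assume that $N$ is large.

{\bf Step-1}: Take $q$ from Lemma~\ref{lem:q} with $C_1e^R=N/2$, and put
\[
\eps=\tfrac12e^{-N/2},\qquad k=1+\Big\lfloor\frac{4\log t}{\eps}\Big\rfloor\le1+8ne^{-N/2},\qquad g=(1+\eps q)^k.
\]
Then $g(0)=1$, and $|g|\ge2^{-k}$ on $\overline\D$ because $|\eps q|\le\frac12$ there. Also
\[
\deg g\le kN\log N\le\frac n{\log n}+8ne^{-N/2}N\log N\le\frac n2.
\]
Thus $g(z)=\prod_{j=1}^n(1-\bar a_jz)$, where $|a_j|<1$ and at least half of the $a_j$ vanish. Define
\[
g^*(z)=z^n\overline{g(1/\bar z)}=\prod_{j=1}^n(z-a_j),\qquad p=g+g^*.
\]
The polynomial $p$ is monic of degree $n$. The quotient $g^*/g$ is a Blaschke product, so $|g^*|\le|z|^{n/2}|g|$ in $\D$. Therefore
\begin{equation}\label{eq:plower}
|p(z)|\ge|g(z)|(1-|z|^{n/2})>0\quad(z\in\D),\qquad |p(z)|=|z|^n|p(1/\bar z)|\quad(z\ne0).
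\end{equation}
In particular $p\in\PP_n(\T)$.

{\bf Step-2}: If $\Re q(z)\ge1$ and $|z|^{n/2}\le\eps/4$, then \eqref{eq:plower} gives
\[
\log|p(z)|\ge k\log(1+\eps)+\log(1-\eps/4)\ge\tfrac34k\eps-\tfrac12\eps\ge\tfrac14k\eps>\log t.
\]
If $|z|^n\ge2^{k+2}t$, then \eqref{eq:plower} gives $|p(z)|\ge|z|^n2^{-k}(1-|z|^{-n/2})>t$. So $\Lambda_p(t)$ is covered by $\{\Re q<1\}\cap\D$ and the annulus $\{(\eps/4)^2<|z|^n<2^{k+2}t\}$. This annulus has area at most $C(N+k+\log t)/n\le C/(\log N)^2$. Since $R=\log N+O(1)$, we obtain
\[
m(\Lambda_p(t))\le\frac{\pi}{2R}+\frac C{R^2}\le\frac{\pi}{2\log N-C}.\qedhere
\]
\end{proof}

For Theorem~\ref{thm:below}, take $p=z^n-1$ and $t<1$. The substitution $\omega=p(z)$ gives
\[
m(\Lambda_p(t))=\frac1n\int_{\D_t}|1+\omega|^{\frac2n-2}\,dm(\omega)\le2^{2/n}\,\frac\pi n\log\frac1{1-t^2}.
\]
Together with $\kappa_n(\T,t)\le\kappa_n(\T,1)$, this shows that
\begin{equation}\label{eq:upbelow}
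\kappa_n(\T,t_n)\le(1+o(1))\min(X_n,Y_n).
\end{equation}

\section{Proof of Theorem~\ref{thm:harm}}

\subsection{Equidistribution of the sign}
For a nonconstant holomorphic function $F$ and $\tau>0$, put
\[
H=\frac{F'}F,\qquad \rho_\tau=\frac{|H|^2}{|H|^2+\tau^2},
\]
with $\rho_\tau=1$ at the zeros of $F$. This is a smoothed indicator of the set $\{|H|>\tau\}$.

\begin{lemma}\label{lem:half}
Let $F$ be nonconstant and holomorphic near $\overline{\D_b}$, with $F(0)=\frac12$. Let $T$ be the mean of $\log^+|F|$ over $|z|=b$. Then for every $\tau>0$,
\[
\Big|\int_{\D_b}\rho_\tau\sgn(\Re F)\,dm\Big|\le Cb^{3/2}(1+T)^{1/4}\tau^{-1/2}.
\]
\end{lemma}

\begin{proof}
Replacing $F(z)$ by $F(bz)$ and $\tau$ by $b\tau$, we may assume that $b=1$. Put $\delta=(1+T)^{1/4}\tau^{-1/2}$. We may also assume that $\delta\le1/5$, and then $\delta\tau\ge1$.

The function $U=\log(|F'|^2+\tau^2|F|^2)$ is subharmonic, and away from the zeros of $F$,
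\[
\Delta U=\frac{4\tau^2|H'|^2}{(|H|^2+\tau^2)^2}.
\]
The Poisson integral gives $\log^+|F|\le2T/\delta$ on $\D_{1-\delta}$. By Cauchy's estimate, $U\le4T/\delta+\log(2\tau^2)$ on $\overline{\D_{1-2\delta}}$, while $U(0)\ge\log(\tau^2/4)$. Jensen's formula on $\D_{1-2\delta}$ therefore yields
\begin{equation}\label{eq:mass}
\int_{\D_{1-3\delta}}\Delta U\,dm\le\frac{C(1+T)}{\delta^2}.
\end{equation}

Let $\alpha=\arg F$. It is locally harmonic away from the zeros of $F$, and $|\nabla\alpha|=|H|$. The vector field $V=\nabla\alpha/(|H|^2+\tau^2)$ satisfies
\[
V\cdot\nabla\alpha=\rho_\tau,\qquad|V|\le\frac1{2\tau},\qquad|\dv V|\le\frac{2|H|^2|H'|}{(|H|^2+\tau^2)^2}\le\frac{\sqrt{\Delta U}}\tau.
\]
The function $S=\arcsin(\sin\alpha)$ is single valued, bounded, and locally Lipschitz away from the zeros of $F$. Almost everywhere, $\nabla S=\sgn(\Re F)\nabla\alpha$.

Let $\psi$ be the radial function that equals $1$ on $\D_{1-4\delta}$, vanishes off $\D_{1-3\delta}$, and is linear in $|z|$ in between. Apply the divergence theorem to $\psi SV$. This field is bounded, so small circles around the zeros of $F$ contribute nothing in the limit. Using Cauchy--Schwarz and \eqref{eq:mass}, we get
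\[
\Big|\int\psi\rho_\tau\sgn(\Re F)\,dm\Big|=\Big|\int S\,(\nabla\psi\cdot V+\psi\dv V)\,dm\Big|\le\frac{C\sqrt{1+T}}{\tau\delta}=C\delta.
\]
Replacing $\psi$ by $\mathbf 1_\D$ changes the integral on the left by at most $C\delta$.
\end{proof}

\subsection{The growth argument}
We now prove the lower bound in Theorem~\ref{thm:harm}. The hypothesis weakens as $\beta$ increases, so we may assume that $R=\log\beta$ is large. Rescale so that $u$ is harmonic in $\D_R$, and put $a(r)=m(\{u<0\}\cap\D_r)$. It is enough to prove that
\begin{equation}\label{eq:goal}
a(R)\ge\frac\pi2R-C.
\end{equation}
We may therefore assume that $a(R)\le\pi R/2$.

Fix a large absolute constant $r_*$, and assume that $R\ge4r_*$. Let $r_0$ be the least number in $[r_*,R]$ such that
\begin{equation}\label{eq:linear}
a(r)\le2\pi r\qquad(r_0\le r\le R).
\end{equation}
Then $r_0\le R/4$. By continuity, either $r_0=r_*$ or $a(r_0)=2\pi r_0$. In both cases
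\begin{equation}\label{eq:start}
a(r_0)\ge2\pi(r_0-r_*).
\end{equation}

Normalize $u$ so that $\sup_{\D_{r_0/4}}|u|=\frac12$. Let $f$ be holomorphic with $\Re f=u$ and $f(0)=0$, and define
\[
F=\frac{1+f}2,\qquad w=\log^+|F|,\qquad T(r)=\frac1{2\pi}\int_0^{2\pi}w(re^{i\theta})\,d\theta,\qquad J(r)=\int_{\D_r}|\nabla w|^2\,dm.
\]
The function $w$ is subharmonic and locally Lipschitz, and $T$ and $J$ are continuous and nondecreasing. By the Borel--Carath\'eodory inequality, $|f|\le1$ on $\D_{r_0/8}$, so $w=0$ there. Note also that $\{\Re F<0\}\subset\{u<0\}$.

\medskip
{\bf Step-1} (initial growth): We claim that
\begin{equation}\label{eq:TJ}
T(r)\le\sqrt{J(r)\log r}\quad\text{and}\quad J(r)\ge e^{cr}\qquad(r_0\le r<R).
\end{equation}
Integration along rays gives
\[
T(r)\le\frac1{2\pi}\int_{r_0/8<|z|<r}\frac{|\nabla w|}{|z|}\,dm,
\]
and the first inequality follows by Cauchy--Schwarz, since $r_0\ge8$.

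By \eqref{eq:linear}, the set $\{u<0\}$ occupies a fraction at most $8/r$ of $\D_{r/2}$. Since $r_*$ is large, Theorem~\ref{thm:NPS} on this disc gives
\[
\sup_{\D_{r/2}}|u|\ge\exp(e^{cr})\sup_{\D_{r/4}}|u|\ge\tfrac12\exp(e^{cr}).
\]
Hence $3T(r)\ge\sup_{\D_{r/2}}w\ge e^{cr}-3$. The second inequality in \eqref{eq:TJ} now follows from the first.

\medskip
{\bf Step-2} (weighted length): For $r_0\le r<R$, put $\tau(r)=2^{j/3}$, where $j$ is the integer with $2^j\le J(r)<2^{j+1}$. Define
\[
\rho(z)=\rho_{\tau(|z|)}(z),\qquad A(r)=\int_{|z|=r}\rho\,ds,
\]
where $ds$ is arc length. We claim that
\begin{equation}\label{eq:factor2}
\int_r^{r'}A\le2\big(a(r')-a(r)\big)+C\qquad(r_0\le r<r'<R).
\end{equation}
Almost everywhere, $\rho\le2\cdot\mathbf 1_{\{u<0\}}+\rho\sgn(\Re F)$. Split $[r,r']$ into the intervals on which $j$ is constant. At either endpoint $b$ of the interval with index $j$, \eqref{eq:TJ} gives $b\le Cj$ and $T(b)\le C2^{j/2}\sqrt j$. Apply Lemma~\ref{lem:half} with $\tau=2^{j/3}$ to the two corresponding discs and subtract. The integral of $\rho\sgn(\Re F)$ over the annulus between them is at most $Cj^22^{j/8-j/6}$ in absolute value. Summing over $j$ proves \eqref{eq:factor2}. In particular, by \eqref{eq:linear},
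\begin{equation}\label{eq:Alinear}
\int_{r_0}^rA\le Cr\qquad(r_0\le r<R).
\end{equation}

\medskip
{\bf Step-3} (a differential inequality): Put
\[
Q(r)=\frac{J'(r)+2\pi r\tau(r)^2}{J(r)},\qquad \xi(r)=\sqrt{\frac{A(r)Q(r)}{2\pi}},\qquad \mu(r)=\min_{|z|=r}w.
\]
By \eqref{eq:TJ}, $r\tau^2/J\le rJ^{-1/3}\le re^{-cr/3}$. Therefore
\begin{equation}\label{eq:Q}
\int_{r_0}^R\frac{r\tau^2}{J}\,dr\le C,\qquad\int_r^{r'}Q\le\log\frac{J(r')}{J(r)}+C.
\end{equation}
Almost everywhere $|\nabla w|$ equals $0$ or $|H|$, so $|\nabla w|^2/\rho\le|\nabla w|^2+\tau^2$. Thus, for almost every $r$,
\begin{equation}\label{eq:energy}
\int_{|z|=r}\frac{|\nabla w|^2}\rho\,ds\le QJ,\qquad\int_{|z|=r}|\nabla w|\,ds\le\sqrt{AQJ}=\xi\sqrt{2\pi J}.
\end{equation}
If $\phi$ is locally Lipschitz and vanishes where $|F|\le1$, then $\log|F|$ is harmonic near its support. Green's formula then gives
\begin{equation}\label{eq:green}
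\int_{\D_r}\nabla\phi\cdot\nabla w\,dm=\int_{|z|=r}\phi\,\partial_rw\,ds.
\end{equation}

For almost every $r$, the weight $\rho$ is continuous and positive on $|z|=r$. Parametrize this circle by $\int\rho\,ds\in[0,A]$, starting at a point where $w=\mu$. Then $w-\mu$ vanishes at both ends of $[0,A]$, and Wirtinger's inequality reads
\[
\int_{|z|=r}(w-\mu)^2\rho\,ds\le\frac{A^2}{\pi^2}\int_{|z|=r}\frac{(\partial_sw)^2}\rho\,ds.
\]
Consequently
\[
\int_{|z|=r}(w-\mu)\,\partial_rw\,ds\le\frac A\pi\Big(\int_{|z|=r}\frac{(\partial_sw)^2}\rho\,ds\Big)^{1/2}\Big(\int_{|z|=r}\frac{(\partial_rw)^2}\rho\,ds\Big)^{1/2}\le\frac{AQJ}{2\pi}.
\]
Taking $\phi=w$ in \eqref{eq:green} and using \eqref{eq:energy}, we get $J\le\xi^2J+\mu\xi\sqrt{2\pi J}$. That is,
\begin{equation}\label{eq:carleman}
1\le\xi^2+\sqrt{2\pi}\,\xi\,\frac{\mu}{\sqrt J}\qquad\text{for almost every }r\in[r_0,R).
\end{equation}

\medskip
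{\bf Step-4} (removing the minimum): For $2r_0\le r<R$, put
\[
r^-=r-r^{3/4}\ge\frac r2,\qquad\gamma(r)=\frac1{r^2}\int_{r^-}^rA\le\pi.
\]
Since $\mu\le T\le\sqrt{J\log r}$, \eqref{eq:carleman} gives the crude bound $\xi\ge c/\sqrt{\log r}$. By Cauchy--Schwarz, \eqref{eq:Alinear} and \eqref{eq:Q},
\[
\frac{cr^{3/2}}{\log r}\le\Big(\int_{r^-}^r\xi\Big)^2\le\int_{r^-}^rA\int_{r^-}^rQ\le Cr\Big(\log\frac{J(r)}{J(r^-)}+C\Big).
\]
Hence $J(r^-)\le CJ(r)\exp(-c\sqrt r/\log r)$, and \eqref{eq:TJ} gives
\begin{equation}\label{eq:back}
T(r^-)\le Cr^{-2}\sqrt{J(r)}.
\end{equation}

Now fix a radius $r$ at which the formulas of Step-3 hold and $\xi(r)\le1$. Write $\mu,J,\tau,\gamma$ for the values at $r$, and let $\phi=\min(w,\mu)$. By \eqref{eq:green} and \eqref{eq:energy},
\[
\int_{\D_r}|\nabla\phi|^2\,dm=\mu\int_{|z|=r}\partial_rw\,ds\le\mu\sqrt{2\pi J}.
\]
On $|z|=r$ we have $\phi=\mu$, and the mean of $\phi$ over $|z|=r^-$ is at most $T(r^-)$. In the annulus between these circles, $|\nabla\phi|^2/\rho\le|\nabla\phi|^2+\tau^2$. Integrating along rays and applying Cauchy--Schwarz with the weight $\rho$, we obtain
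\[
\mu-T(r^-)\le\frac1{\pi r}\int_{r^-<|z|<r}|\nabla\phi|\,dm\le\sqrt\gamma\,\big(\mu\sqrt{2\pi J}+\pi r^2\tau^2\big)^{1/2}\le\frac\mu2+C\gamma\sqrt J+Cr\tau.
\]
By \eqref{eq:TJ}, $r\tau/\sqrt J\le rJ^{-1/6}\le Cr^{-2}$. Together with \eqref{eq:back}, this gives $\mu/\sqrt J\le C(r^{-2}+\gamma)$. Then \eqref{eq:carleman} yields
\begin{equation}\label{eq:sharp}
1\le\xi(r)+C\big(r^{-2}+\gamma(r)\big).
\end{equation}
This is trivial when $\xi(r)>1$, so it holds for almost every $r\in[2r_0,R)$.

The error term has bounded integral. Indeed, if $r^-<x<r$, then $r<x+(2x)^{3/4}$. So by Fubini's theorem, and by \eqref{eq:Alinear} on dyadic intervals,
\[
\int_{2r_0}^R\gamma(r)\,dr\le C\int_{r_0}^RA(x)\,x^{-5/4}\,dx\le C.
\]
Now integrate \eqref{eq:sharp} over $[2r_0,R-2]$. Using $2\xi\le A/\pi+Q/2$, \eqref{eq:Q} and $J(2r_0)\ge1$, we get
\begin{equation}\label{eq:main}
2R-4r_0\le\frac1\pi\int_{2r_0}^{R-2}A+\frac12\log J(R-2)+C.
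\end{equation}

\medskip
{\bf Step-5} (using the hypothesis): Put $W=\sup_{\D_{R-1}}w$ and $A_*=\int_{R-2}^{R-1}A\le2\pi R$. For almost every $r\in[R-2,R-1]$, \eqref{eq:green} and \eqref{eq:energy} give $J\le W\sqrt{AQJ}$, that is, $1\le W\sqrt{AQ/J}$. By Cauchy--Schwarz and the first bound in \eqref{eq:Q},
\[
1\le W^2A_*\int_{R-2}^{R-1}\Big(\frac{J'}{J^2}+\frac{2\pi r\tau^2}{J^2}\Big)dr\le\frac{CW^2A_*}{J(R-2)}.
\]
Thus
\begin{equation}\label{eq:end}
J(R-2)\le CW^2A_*.
\end{equation}

The Borel--Carath\'eodory inequality and the hypothesis give
\[
\sup_{\D_{R-1}}|f|\le2R\sup_{\D_R}u\le2Re^\beta\sup_{\D_{R/2}}|f|.
\]
We have $w\le\log^+|f|\le w+\log3$, and $w\le7T(2R/3)$ on $\D_{R/2}$. Hence
\[
W\le\beta+\log(6R)+7T(2R/3).
\]
By \eqref{eq:back} with $r=R-2$, and by \eqref{eq:end}, $T(2R/3)\le CR^{-3/2}W$. For large $R$ it follows that $W\le3\beta=3e^R$. So \eqref{eq:end} gives
\[
\frac12\log J(R-2)\le R+\frac12\log A_*+C\le R+\frac{A_*}\pi+C.
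\]
Insert this in \eqref{eq:main}, and then use \eqref{eq:factor2} and \eqref{eq:start}:
\[
R-4r_0\le\frac1\pi\int_{2r_0}^{R-1}A+C\le\frac2\pi\big(a(R)-a(r_0)\big)+C\le\frac2\pi a(R)-4r_0+4r_*+C.
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:harm}.\qed

\section{Proofs of lower bounds in Theorems~\ref{thm:one}, \ref{thm:above}, \ref{thm:below}}

Given $p=\prod_{j=1}^n(z-a_j)\in\PP_n(\overline\D)$, put
\[
g(z)=\prod_{j=1}^n(1-\bar a_jz),\qquad B=\frac pg,\qquad u=\log|g|.
\]
This factorization was used in \cite{KLR} to study normality. The function $B$ is a finite Blaschke product, so $|p|\le|g|$ in $\D$. The function $u$ is harmonic in $\D$, with $u(0)=0$ and $u\le n$. Also $\{u<0\}\cap\D\subset\Lambda_p$. If $u\equiv0$, then $p=z^n$.

\subsection{Two lemmas}

\begin{lemma}\label{lem:local}
Let $n\ge2$, and let $h$ be a polynomial of degree at most $n$ with no zeros in the disc $D=\{|z-z_0|<\delta\}$. Then
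\[
m\big(\{z\in D:|h(z)|\le|h(z_0)|\}\big)\ge\frac{\pi\delta^2}{2\log n+C}.
\]
\end{lemma}

\begin{proof}
We may assume that $D=\D$, that $h(0)=1$, and that $h$ is nonconstant. Put $v=\log|h|$ and $\eta=\sup_{\D_{1/2}}|v|$. We claim that $\sup_\D v\le4^{n+1}\eta$. If $\eta>\frac12$, this follows from $v\le n\log2$. If $\eta\le\frac12$, the Borel--Carath\'eodory inequality gives $|\log h|\le2\eta$ on $\D_{1/4}$, so $|h-1|\le4\eta$ there. Since $h-1$ has degree at most $n$, we get $v\le|h-1|\le4^{n+1}\eta$ on $\D$. Now apply Theorem~\ref{thm:harm} with $\beta=(n+1)\log4$.
\end{proof}

Taking $h=g$ and $D=\D$ already gives $m(\Lambda_p\cap\D)\ge\pi/(2\log n+C)$. So the leading term $\pi/(2\log n)$ is also correct if only the part of the lemniscate inside $\D$ is counted.

\begin{lemma}\label{lem:branches}
Let $p\in\PP_n(\overline\D)$, $0<t<1$ and $r>0$, and suppose that $|p|\ge t$ on $\D_r$. Then
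\begin{equation}\label{eq:br1}
\pi r^2\log\frac1{1-t^2}\le n\,m(\Lambda_p(t)).
\end{equation}
If, for each $\omega\in\D_t$, at most $\nu$ solutions of $p(z)=\omega$ lie in a given disc $G$, then also
\begin{equation}\label{eq:br2}
\pi r^2\log\frac1{1-t^2}\le2\nu\,m(\Lambda_p(t)\cap G)+2n\,m(\Lambda_p(t)\setminus G).
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega\in\D_t$ be a regular value of $p$. All solutions of $p(z)=\omega$ satisfy $|z|\ge r$. Evaluating the partial fraction expansion of $1/(p-\omega)$ at the origin gives
\[
\frac1{\omega-p(0)}=\sum_{p(z)=\omega}\frac1{zp'(z)},\qquad\text{so}\qquad\frac r{|\omega-p(0)|}\le\sum_{p(z)=\omega}\frac1{|p'(z)|}.
\]
Square this inequality and apply Cauchy--Schwarz. For \eqref{eq:br1} apply it to the whole sum. For \eqref{eq:br2} apply it separately to the terms inside and outside $G$. Then integrate over $\omega\in\D_t$. For every Borel set $G'$, a change of variables gives
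\[
\int_{\D_t}\ \sum_{z\in G',\ p(z)=\omega}|p'(z)|^{-2}\,dm(\omega)=m(\Lambda_p(t)\cap G').
\]
Since $t\le|p(0)|\le1$, we also have
\[
\int_{\D_t}\frac{dm(\omega)}{|\omega-p(0)|^2}=\int_0^t\frac{2\pi x\,dx}{|p(0)|^2-x^2}\ge\pi\log\frac1{1-t^2}.
\]
Both estimates follow.
\end{proof}

\subsection{Level-1 lemniscates}
Let $n$ be large, $L=\log n$, and $p\in\PP_n(\overline\D)$. We may assume that $m(\Lambda_p)\le2/L$, and then $u\not\equiv0$. Put
\[
r_n=1-\frac{100}L,\qquad y=L^2\,m(\Lambda_p\setminus\D_{r_n}),\qquad\eta=e^{-\lambda}=\sup_{\D_{2/5}}|u|.
\]

\begin{lemma}\label{lem:layer}
With this notation, $\lambda\le(1+50y)\,n/L^2$.
\end{lemma}

\begin{proof}
We may assume that $\lambda\ge n/L^2$. Write $\log g=\sum_{k\ge1}c_kz^k$. Then $|c_k|=\frac1k|\sum_j\bar a_j^{\,k}|\le n$, and $|c_k|\le2\eta(5/2)^k$ by the definition of $\eta$. Use the second bound for $k\le\lambda$ and the first for $k>\lambda$. For $|z|\le1-1/L$ this gives
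\[
|u(z)|\le4\Big(\frac5{2e}\Big)^\lambda+nLe^{-\lambda/L}\le1.
\]
Hence $|p|\le e$ on $\overline{\D_{1-1/L}}$.

Since $\Lambda_p$ has small area, there is a point $\zeta\in\D_{1/5}$ with $|p(\zeta)|>1$. Then $|B(\zeta)|\ge e^{-\eta}$. A zero of $p$ in $\D_{2/5}$ would force $|B(\zeta)|\le3/5$, so there is no such zero. Harnack's inequality for $-\log|B|$ in $\D_{2/5}$ gives $-\log|B|\le9\eta$ on $\D_{1/5}$. Therefore $|p|\ge1-10\eta$ on $\D_{1/5}$.

Put $t=1-11\eta$. For $\omega\in\D_t$ we have $|p(0)-\omega|\ge\eta$. By Jensen's formula on $\D_{1-1/L}$, the number of solutions of $p(z)=\omega$ in $\D_{r_n}$ is at most $(\lambda+2)L/99\le\lambda L/50$. Now \eqref{eq:br2}, with $r=1/5$ and $G=\D_{r_n}$, gives
\[
\frac\pi{25}(\lambda-\log22)\le2\cdot\frac{\lambda L}{50}\cdot\frac2L+\frac{2ny}{L^2}.
\]
Since $\lambda$ is large and $\pi>3$, this implies $\lambda\le50ny/L^2$.
\end{proof}

Since $r_n/2\ge2/5$, we have $\sup_{\D_{r_n}}u\le n\le e^{L+\lambda}\sup_{\D_{r_n/2}}|u|$. By Lemma~\ref{lem:layer}, Theorem~\ref{thm:harm} applies on $\D_{r_n}$ with $\beta=C(1+y)n/L^2$. Writing $R=L-2\log L$, we conclude that
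\[
m(\Lambda_p)\ge\frac{\pi r_n^2}{2R+2\log(1+y)+C}+\frac y{L^2}\ge\frac\pi{2R}+\frac{y-C\log(1+y)-C}{L^2}\ge\frac\pi{2R}-\frac C{L^2}.
\]
This is the lower bound in Theorem~\ref{thm:one}.\qed

\subsection{Level above 1 lemniscates}
If $N=n/(\log n)^2$, the lower bound in Theorem~\ref{thm:above} follows from Theorem~\ref{thm:one} by monotonicity in $t$. Suppose then that $N=\log(n/\log t)$, and let $p\in\PP_n(\overline\D)$. We may assume that $m(\Lambda_p(t))<\pi/4$. Then $u\ge\log|p|>\log t$ at some point of $\D_{1/2}$, so
\[
\sup_\D u\le n\le e^N\sup_{\D_{1/2}}|u|.
\]
Theorem~\ref{thm:harm} with $\beta=N$ gives $m(\Lambda_p(t))\ge\pi/(2\log N+C)$.\qed

\subsection{Level below 1 lemniscates}
By \eqref{eq:upbelow}, it remains to bound the area from below for sequences $p_n\in\PP_n(\overline\D)$ with
\[
m(\Lambda_{p_n}(t_n))\le2\min(X_n,Y_n).
\]
Let $g_n$ and $B_n$ be associated with $p_n$ as above.

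\begin{proof}[Proof of Theorem~\ref{thm:below}(a)]
Here $m(\Lambda_{p_n}(t_n))=o(1/\log n)$. As in the normality argument of \cite{KLR}, Lemma~\ref{lem:local} shows that on any compact subset of $\D$ we have $|g_n|>t_n$ for large $n$. Since $g_n(0)=1$ and $\inf t_n>0$, Harnack's inequality for $\log(|g_n|/t_n)$ shows that the $g_n$ are locally uniformly bounded in $\D$. The same then holds for $p_n$ and $p_n'$.

A zero of $p_n$ in a given compact subset of $\D$ would therefore be the centre of a disc in $\Lambda_{p_n}(t_n)$ whose radius does not depend on $n$. So for large $n$ there is no such zero. Applying Lemma~\ref{lem:local} to $p_n$ itself, we see that for each $r<1$ we have $|p_n|>t_n$ on $\D_r$ for large $n$. By \eqref{eq:br1}, $m(\Lambda_{p_n}(t_n))\ge r^2X_n$ for large $n$. Let $r\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}(b)]
Here $t_n\to1$. Fix $0<\delta<1/4$ and let $n$ be large. If $|g_n|\le t_n$ at some point of $\D_\delta$, then Lemma~\ref{lem:local} gives $m(\Lambda_{p_n}(t_n))\ge\pi(1-\delta)^2/(2\log n+C)$.

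Otherwise, Harnack's inequality for $\log(|g_n|/t_n)$ gives $|g_n|\le t_n^{-2}$ on $\D_{\delta/2}$. The lemniscate has small area, so $|p_n(\zeta)|>t_n$ for some $\zeta\in\D_{\delta/2}$. Then $|B_n(\zeta)|\ge t_n^3$, which tends to $1$. Hence $p_n$ has no zeros in $\D_{1-\delta}$ for large $n$. On the other hand $2Y_n<\delta^2X_n$, so \eqref{eq:br1} shows that $|p_n(z_0)|<t_n$ for some $z_0\in\D_\delta$. Lemma~\ref{lem:local}, applied to $p_n$ on the disc with centre $z_0$ and radius $1-2\delta$, gives
\[
m(\Lambda_{p_n}(t_n))\ge\frac{\pi(1-2\delta)^2}{2\log n+C}.
\]
This bound thus holds in both cases. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\end{document}
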